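\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sz}{\mathbf S}
\newcommand{\I}{\mathbf I}
\newcommand{\J}{\mathbf J}
\newcommand{\HH}{\mathbf H}
\newcommand{\M}{\mathbf M}
\newcommand{\LL}{\mathbf L}
\newcommand{\ii}{\mathbf i}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\pf}{\noindent{\bf Proof}~~}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}~~}

\begin{document}
\begin{center}
{\LARGE\bf Szeg\H{o} projections on domains of monomial type}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We solve the $\LL^p$-regularity problem for the Szeg\H{o} projection on
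bounded domains in $\mathbb C^n$ defined by a sum of squared moduli of
monomials. Either the projection is of weak type $(1,1)$ and bounded for
all $1<p<\infty$, or it is bounded only for $p=2$. A finite condition on
the exponents decides between the two. The first case includes the
bounded form of Herbort's domain. If surface measure is replaced by the
Levi measure, the first case always holds.
\end{abstract}

\section{Introduction}

The $\LL^p$-theory of the Szeg\H{o} projection in several variables starts
with Kor\'anyi and V\'agi \cite{KV}, who treated the ball. Boundedness for
$1<p<\infty$ was then obtained by Phong and Stein \cite{PS} for strongly
pseudoconvex domains, Bonami and Lohou\'e \cite{BL} for complex
ellipsoids, Nagel, Rosay, Stein and Wainger \cite{NRSW} for finite type in
$\mathbb C^2$, McNeal and Stein \cite{MS} for convex domains of finite
type, Koenig \cite{Ko} for comparable Levi eigenvalues, Nagel and Stein
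\cite{NS} for decoupled domains, and Charpentier and Dupain
\cite{CD1,CD2} for locally diagonalizable Levi forms and completely
geometrically separated domains.

Sums of squares of monomials are the standard test for going beyond these
classes. Herbort \cite{He} found that $|z_1|^6+|z_1z_2|^2+|z_2|^6$
produces a logarithm in the growth of the Bergman kernel. Two
homogeneities compete there, and no single polydisc describes the kernel.
Kamimoto \cite{Ka} and Nagel and Pramanik \cite{NP1,NP2,NP3} developed
diagonal estimates, maximal theorems and transformation formulas for such
geometries. To our knowledge, the $\LL^p$-boundedness of the Szeg\H{o}
projection has remained open, for Herbort's example as well. The sharp
results of Bender, Chakrabarti, Edholm and Mainkar \cite{BCEM} concern the
Bergman projection on monomial polyhedra, which are not smooth.

Here we settle the question for bounded domains in every dimension. Let
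$n\ge2$. A {\it lattice point} means a nonzero vector in $\R^n$ with
nonnegative integer entries. Let $A$ be a set of $q$ lattice points which
contains a multiple of each coordinate vector, and let $c_a>0$. Put
\begin{equation}
p_a(z)=c_a|z^a|^2,\qquad P=\sum_{a\in A}p_a,\qquad
\Omega=\{z\in\mathbb C^n: P(z)<1\},\qquad X=\partial\Omega.
\end{equation}
The domain is bounded and pseudoconvex with real-analytic boundary, hence
of finite type.

Let $\sigma\ne0$ be a finite measure on $X$, invariant under the torus
$\mathbb T^n$ and absolutely continuous with respect to surface measure.
The Szeg\H{o} projection is the orthogonal projection of $\LL^2(\sigma)$
onto the closure of the holomorphic polynomials:
\begin{equation}
\Sz f=\sum_{\beta}\frac{\langle f,z^\beta\rangle}{\|z^\beta\|_2^2}\,z^\beta .
\end{equation}
For surface measure its range is the usual Hardy space.

$\diamond$ {\small The constants $C,c>0$, and those implicit in $\lesssim$,
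$\sim$ and $O(\cdot)$, may depend on $\Omega$, $\sigma$ and $p$. We write
$\one=(1,\ldots,1)$, and $|\alpha|=\alpha\cdot\one$ if $\alpha$ has
nonnegative entries.}

\head{Spanning condition}{\it For $\omega\in[0,\infty)^n$ with
$\min_i\omega_i=0$, let $A_\omega=\{a\in A: a\cdot\omega\le1\}$. For every
such $\omega$,}
\begin{equation}\label{span}
\text{\it if each variable $z_i$ occurs in some $z^a$ with $a\in A_\omega$,
then $\one\in\spn A_\omega$.}
\end{equation}
Only finitely many sets $A_\omega$ arise, and the coefficients $c_a$ play
no role.

\head{Theorem One}{\it Let $\sigma$ be surface measure. If (\ref{span})
holds, then
\begin{equation}\label{result}
\sigma\{|\Sz f|>\lambda\}\le\frac C\lambda\|f\|_1,\qquad
\|\Sz f\|_p\le C_p\|f\|_p,\qquad 1<p<\infty.
\end{equation}
If (\ref{span}) fails, then $\Sz$ is unbounded on $\LL^p$ for every $p\ne2$.}

\medskip
As an example, take positive integers $j,k,l,m$ and the domain
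\[
|z_1|^{2l}+|z_1^jz_2^k|^2+|z_2|^{2m}+|z_3|^2<1.
\]
The only subset of $A$ which involves all variables without spanning
$\R^3$ is $\{(j,k,0),(0,0,1)\}$. It is an $A_\omega$ exactly when
$j/l+k/m<1$. So (\ref{result}) holds if and only if $j=k$ or
$j/l+k/m\ge1$. Herbort's exponents $j=k=1$, $l=m=3$ are regular, whereas
$j=2$, $k=1$, $l=m=4$ are not.

The obstruction comes from the measure. Let $\vartheta$ be the restriction
of $\operatorname{Im}\partial P$ to $X$. The {\it Levi measure} is
$|\vartheta\wedge(d\vartheta)^{n-1}|$.

\head{Theorem Two}{\it Let $\sigma$ be the Levi measure. Then
(\ref{result}) holds for every $A$.}

\medskip
Both positive statements follow from one result. Define $H_\alpha\ge0$ by
$e^{-H_\alpha}=|z^\alpha|^2/\sup_\Omega|z^\alpha|^2$.

\head{Theorem Three}{\it The estimates (\ref{result}) hold whenever there
are $C$ and $d$ such that
\begin{equation}\label{growth}
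\int_Xe^{-H_\alpha/R}\,d\sigma\le CR^d\int_Xe^{-H_\alpha}\,d\sigma
\end{equation}
for all lattice points $\alpha$ and all $R\ge1$.}

\medskip
The method has parallels with Wang's work \cite{W} on pseudo differential
operators with mixed homogeneities. He intersects shells, one for each
homogeneity, and splits the indices into two sets $\I$ and $\J$, according
to whether a size is pinned down or only bounded above. On each
intersection the symbol is a normalized bump function, so that every
partial operator is dominated by a maximal function. Our $\LL^p$-estimate follows this last step. Our pieces are defined by
slowly varying norms, and are controlled by one shell for
each monomial of $P$. Two facts are specific to our setting. A lattice
point lies exactly in the span of its set $\I$. As a consequence, a
monomial is almost constant on the pieces of much higher frequency, even
when these are very long. No theorem of \cite{W} is invoked.

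We also borrow the test on monomials, used for weighted Bergman
projections by Dostani\'c \cite{Do} and Zeytuncu \cite{Ze}; Poisson
summation on Reinhardt domains from Fu \cite{Fu}; slowly varying norms
from H\"ormander \cite{Ho}; and the treatment of point masses from
Nazarov, Treil and Volberg \cite{NTV}.

Section 2 constructs the decomposition. Section 3 proves the negative half
of Theorem One and verifies (\ref{growth}) for the two measures. Section 4
contains the lemma on monomials just described. Section 5 estimates the
partial operators. Section 6 deduces Theorem Three from a maximal
inequality, which is proved in Section 7.

\section{Combinatorial estimates on the lattice decomposition}

Off the coordinate hyperplanes, write $z_i=e^{-x_i/2+\ii\theta_i}$. Then
$p_a=c_ae^{-a\cdot x}$ and $P$ is strictly convex in $x$. Let
$D=\{x\in\R^n:P(x)\le1\}$. Each coordinate is bounded below on $D$.
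Discarding a null set, we identify $X$ with $\partial D\times\mathbb T^n$.
Then $\sigma=\sigma_0\otimes d\theta$, where $d\theta$ has total mass one.

Let $\alpha\in[0,\infty)^n$ be nonzero, with support
$T=\{i:\alpha_i>0\}$. We regard $\R^T$ as a subspace of $\R^n$. The
closure of the projection of $D$ to $\R^T$ is
\[
D_T=\Big\{x\in\R^T:\sum_{a\in A\cap\R^T}p_a(x)\le1\Big\}.
\]
Let $y=y(\alpha)$ minimize $\alpha\cdot x$ on $D_T$. Then
$H_\alpha(x)=\alpha\cdot(x-y)$. By convention $p_a(y)=0$ for
$a\notin\R^T$. The Lagrange condition reads
\begin{equation}\label{lagrange}
\alpha=\sum_{a\in A}u_a\,a,\qquad u_a=\nu\,p_a(y),\qquad
\nu=\sum_{a\in A}u_a\sim|\alpha|.
\end{equation}
The first lemma places the convex set
\[
K_\alpha(R)=\{x\in D:H_\alpha(x)\le R\}
\]
inside an intersection of shells.

\begin{lemma}
For $x\in D$ and $\eta>0$,
\begin{gather}
\nu\big(1-P(x)\big)+\sum_{a\in A}\Big(\sqrt{\nu p_a(x)}-\sqrt{u_a}\Big)^2
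\le H_\alpha(x),\label{shell}\\
\sqrt{u_a}\,|a\cdot(x-y)|\le C_\eta\big(1+H_\alpha(x)\big)
\qquad\text{if }u_a\ge\eta.\label{pinned}
\end{gather}
\end{lemma}

\pf Let $G(s)=e^{-s}-1+s$. By (\ref{lagrange}),
\[
H_\alpha(x)=\nu\big(1-P(x)\big)+\sum_{u_a>0}u_aG\big(a\cdot(x-y)\big)
+\sum_{u_a=0}\nu p_a(x).
\]
All terms are nonnegative. Since $G(s)-(1-e^{-s/2})^2=2G(s/2)\ge0$, we get
(\ref{shell}). Since $G(s)\ge\frac13\min\{|s|,s^2\}$, we get
(\ref{pinned}). \qed

For a lattice point $\alpha$, split $A=\I\cup\J$ by
\begin{equation}
\I=\{a:u_a\ge\eta\},\qquad \J=\{a:u_a<\eta\}.
\end{equation}
The constant $\eta\in(0,1)$ is fixed by the next lemma.

\begin{lemma}\label{IJ}
If $\eta$ is small enough, every lattice point satisfies
\[
\alpha=\sum_{a\in\I}\big(u_a+O(1)\big)a.
\]
In particular $\alpha\in\spn\I$, and $T$ is the set of variables occurring
in $\I$.
\end{lemma}

\pf Subsets of $A$ span finitely many rational subspaces. An integer
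vector outside one of them has distance at least $c$ from it. The distance
from $\alpha$ to $\spn\I$ is $O(\eta)$, so it is zero for small $\eta$.
Thus $\sum_{\J}u_aa$ is a bounded vector of $\spn\I$, and is a combination
of $\I$ with bounded coefficients. \qed

\begin{lemma}\label{floor}
Let $x\in\partial D$ and $t\ge q$. The lattice point
$\beta=\sum_a\lfloor tp_a(x)\rfloor a$ satisfies $|\beta|\sim t$ and
$H_\beta(x)\le q$.
\end{lemma}

\pf Some $p_a(x)$ is at least $1/q$, so $|\beta|\sim t$. Put
$n_a=\lfloor tp_a(x)\rfloor$. For $x'\in D$,
\[
\beta\cdot(x-x')\le\sum_{n_a\ge1}n_a\log\frac{tp_a(x')}{n_a}
\le\sum_{n_a\ge1}\big(tp_a(x')-n_a\big)\le t-\sum_an_a\le q.
\]
Take the supremum over $x'$. \qed

For any nonzero $\alpha\in[0,\infty)^n$, define a symmetric convex set and
a norm on $\R^T$ by
\[
E_\alpha=K_\alpha(1)-K_\alpha(1),\qquad
\|v\|_\alpha=\sup_{\theta\in E_\alpha}v\cdot\theta.
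\]
Here $E_\alpha=E'_\alpha\times\R^{T^c}$, where $E'_\alpha$ is a bounded
neighborhood of the origin in $\R^T$. Note that $\|\alpha\|_\alpha\le1$.
By (\ref{pinned}), $\|a\|_\alpha\lesssim u_a^{-1/2}$ whenever
$u_a\gtrsim1$.

\begin{lemma}\label{slow}
For $v\in\R^T$ and $x\in D$,
\begin{equation}\label{linear}
|v\cdot(x-y)|\le\|v\|_\alpha\big(1+H_\alpha(x)\big),\qquad
|v_i|\le\alpha_i\|v\|_\alpha.
\end{equation}
If $\beta\in\R^T$ and $\|\beta-\alpha\|_\alpha\le1/8$, then
$\frac78\alpha_i\le\beta_i\le\frac98\alpha_i$ for all $i$, and
\[
\tfrac12(1+H_\alpha)\le1+H_\beta\le2(1+H_\alpha)\ \text{ on }D,\qquad
\tfrac18\|v\|_\alpha\le\|v\|_\beta\le8\|v\|_\alpha.
\]
\end{lemma}

\pf A point of $D_T$ with $H_\alpha<1$ is a limit of projections of points
of $K_\alpha(1)$. This applies to $y$, to the projection of
$y+(x-y)/(1+H_\alpha(x))$, and to $y$ with its $i$-th coordinate increased
by less than $1/\alpha_i$. So (\ref{linear}) holds.

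Consequently $\beta\cdot(x-y)$ differs from $H_\alpha(x)$ by at most
$\frac18(1+H_\alpha(x))$, and its infimum over $D$ lies in $[-\frac18,0]$.
This compares $H_\beta$ with $H_\alpha$. It follows that
$K_\beta(1)\subset K_\alpha(3)$ and $K_\alpha(1)\subset K_\beta(3)$. Now
(\ref{linear}) compares the norms. \qed

Write $U_\alpha(r)=\{\beta\in\R^T:\|\beta-\alpha\|_\alpha\le r\}$. A
{\it normalized bump function at $\alpha$} is a smooth function on $\R^T$,
supported in $U_\alpha(1)$, whose derivatives of each order $N\ge0$ along
vectors with $\|v\|_\alpha\le1$ are bounded by $C_N$. Let
$0<\ve\le1/32$ be a constant, to be fixed in Lemma \ref{kernel}.

\head{Index class H}{\it Let $\HH$ be a maximal set of lattice points for
which the sets $U_\alpha(\ve/100)$ are pairwise disjoint. Put
$\HH_k=\{\alpha\in\HH:2^{k-2}\le|\alpha|\le2^{k+2}\}$ for $k\ge0$.}

\medskip
If $U_\alpha(1/8)$ meets $U_{\alpha'}(1/8)$, then $\alpha$ and $\alpha'$
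have the same support, and their norms agree within a factor $64$. Hence
the sets $U_\alpha(\ve)$, $\alpha\in\HH$, cover all lattice points. By
comparing volumes, each $U_\alpha(2\ve)$ meets boundedly many others.

By John's ellipsoid theorem, at every lattice point $\alpha$ there is a
normalized bump function $0\le\psi_\alpha\le1$ which equals $1$ on
$U_\alpha(\ve)$ and is supported in $U_\alpha(2\ve)$. Extend it by zero
off $\R^T$. Enumerate $\HH$ and set
\begin{equation}
\delta_\alpha=\psi_\alpha\prod_{\alpha'\text{ before }\alpha}(1-\psi_{\alpha'}).
\end{equation}
Each $\delta_\alpha$ is a normalized bump function at $\alpha$, and
$\sum_{\alpha\in\HH}\delta_\alpha=1$ at every lattice point.

\begin{lemma}\label{overlap}
Let $\alpha_0\in\HH_k$ and $R\ge1$. Then $K_\alpha(R)$ meets
$K_{\alpha_0}(R)$ for at most $CR^q$ indices $\alpha\in\HH_k$.
\end{lemma}

\pf Attach to $\alpha$ the vector
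$\big(2^{-k}\nu,\,(2^{k/2}\sqrt{p_a(y)})_{a\in A}\big)$. By (\ref{shell}),
the vectors in question lie in a box with one side $O(1)$ and $q$ sides
$O(\sqrt R)$. It suffices to show that distinct indices with the same set
$\I$ have vectors at distance at least some constant $\tau>0$.

Suppose that $\alpha,\alpha'$ share $\I$ and that their vectors are closer
than $\tau<1$. Then $\lambda=\nu'/\nu=1+O(\tau)$, and
\[
\alpha'-\lambda\alpha=\sum_a\nu'\big(p_a(y')-p_a(y)\big)a
=\sum_aO\big(\tau(1+\sqrt{u_a})\big)a.
\]
The sum over $\J$ has size $O(\tau)$. It lies in $\spn\I$, because
$\alpha$ and $\alpha'$ do. Therefore
\[
\alpha'-\alpha=O(\tau)\alpha+\sum_{a\in\I}O(\tau\sqrt{u_a})\,a,
\]
and $\|\alpha'-\alpha\|_\alpha\lesssim\tau$. For small $\tau$ this gives
$\alpha'\in U_\alpha(\ve/100)$, so $\alpha'=\alpha$. \qed

\section{Classification for exponents and measures}

The radial field is transversal to $X$. So, when $\sigma$ is surface
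measure, polar coordinates give
\begin{equation}\label{polar}
\int_X|z^\beta|^2d\sigma\sim(|\beta|+n)\int_De^{-(\beta+\one)\cdot x}dx,
\qquad\beta\in[0,\infty)^n.
\end{equation}
For $\xi\in(0,\infty)^n$, contracting $D$ towards $y(\xi)$ gives
\begin{equation}\label{contract}
|K_\xi(R)|\le R^n|K_\xi(1)|\quad(R\ge1),\qquad
\int_De^{-H_\xi/2}dx\le2^n\int_De^{-H_\xi}dx.
\end{equation}

\begin{lemma}\label{negative}
Let $\sigma$ be surface measure. If (\ref{span}) fails, then $\Sz$ is
unbounded on $\LL^p$ for every $p\ne2$.
\end{lemma}

\pf Let (\ref{span}) fail at $\omega$. Shrink $\omega$ slightly, so that
$A_\omega$ is unchanged and $a\cdot\omega<1$ on it. Choose
$w\perp A_\omega$ with $w\cdot\one>0$, so small that
$a\cdot(\omega+w)>1$ for $a\notin A_\omega$.

Let $t\to\infty$. Some $\omega_i$ vanishes, so $P(t\omega)\sim1$, and there
is $x^0=t\omega+O(1)\one$ in $\partial D$. The numbers $e^tp_a(x^0)$ tend
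to infinity on $A_\omega$ and to zero elsewhere. Thus
$\xi=\sum_a\lfloor e^tp_a(x^0)\rfloor a$ has positive entries and is
orthogonal to $w$. By Lemma \ref{floor}, $|\xi|\sim e^t$ and
$H_\xi(x^0)\le q$. The point $x^1=x^0+tw+e^{-t}\one$ satisfies
\[
P(x^1)\le\exp(-e^{-t})\big(1+o(e^{-t})\big)<1,\qquad H_\xi(x^1)\le C.
\]
Hence $\one\cdot x$ has oscillation $\ell\ge ct$ on the convex body
$K=K_\xi(C)$.

Let $\alpha=\xi-\one$. Composing $\Sz$ with the $\alpha$-th Fourier
projection of the torus shows that
\[
\|\Sz\|_{p\to p}\ge\|z^\alpha\|_p\|z^\alpha\|_{p'}\big/\|z^\alpha\|_2^2.
\]
We may take $p>2$ on the right. With $\kappa=\frac12-\frac1p$,
(\ref{polar}) shows that this ratio is comparable to
\[
\big\|e^{-H_\xi/2+\kappa\one\cdot x}\big\|_{\LL^p(D)}\,
\big\|e^{-H_\xi/2-\kappa\one\cdot x}\big\|_{\LL^{p'}(D)}
\Big/\int_De^{-H_\xi}dx.
\]
The denominator is $O(|K|)$ by (\ref{contract}). Contract $K$ by the
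factor $1/4$ towards a maximum point of $\one\cdot x$, and restrict the
first norm to this copy. Use a minimum point for the second norm. The
ratio is then at least $ce^{\kappa\ell/2}$, which tends to infinity. \qed

\begin{lemma}\label{surface}
If (\ref{span}) holds, then surface measure satisfies (\ref{growth}).
\end{lemma}

\pf {\bf 1.} We claim that $\|\one\|_\xi\le C$ for all real $\xi$ with
entries at least $1$. Take $y,\nu,u_a$ associated with $\xi$. Since
$P(y)=1$, we have $\min_iy_i=O(1)$. For a large constant $b$, put
\[
\omega=\frac{y-(\min_iy_i)\one}{\log\nu+b}.
\]
Then $u_a\gtrsim e^{-b}$ on $A_\omega$ and $u_a\lesssim e^{-b}$ elsewhere,
with constants independent of $b$. As $\xi_i=\sum_au_aa_i\ge1$, every
variable occurs in $A_\omega$ once $b$ is large. By (\ref{span}), $\one$ is
a combination of $A_\omega$ with bounded coefficients. The claim follows
from (\ref{pinned}).

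{\bf 2.} Given a lattice point $\alpha$, let
$F(s)=\log\int_De^{-sH_\alpha-\one\cdot x}dx$ for $s>0$, and put
$\xi=s\alpha+\one$. Then $s^2F''(s)$ is the variance of
$(\xi-\one)\cdot x$ for the probability density on $D$ proportional to
$e^{-H_\xi}$. By step {\bf 1} and (\ref{linear}),
\[
|(\xi-\one)\cdot(x-y(\xi))|\lesssim1+H_\xi(x).
\]
So (\ref{contract}) gives $F''(s)\le d/s^2$ for a constant $d$.

The function $F$ is convex, and $F(s)/s\to0$ at infinity because
$\inf_DH_\alpha=0$. Hence $F'(s)\to0$, and $-F'(s)\le d/s$. Therefore
$F(1/R)\le F(1)+d\log R$. By (\ref{polar}), this implies (\ref{growth}).
\qed

\begin{lemma}\label{levi}
The Levi measure satisfies (\ref{growth}) for every $A$.
\end{lemma}

\pf We have $\vartheta=\sum_ap_a\,a\cdot d\theta$. Dividing by
$\sum_ap_a|a|\sim1$ gives the form $g\cdot d\theta$, where $g$ maps
$\partial D$ bijectively onto the open simplex $\{|\xi|=1\}$, with inverse
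$\xi\mapsto y(\xi)$. The associated volume form is a constant multiple of
$dg_1\cdots dg_{n-1}d\theta$. So $\sigma_0$ is comparable to the pull-back
of Lebesgue measure on the simplex.

Fix a lattice point $\alpha$, and define
\begin{gather*}
W(R)=\Big\{\xi\in(0,\infty)^n:\ 0\le|\xi|-|\alpha|\le\sqrt{|\alpha|},\ \
H_\alpha(y(\xi))\le R\Big\},\\
Q=\Big\{\sum_as_aa:\ |s_a|\le1+\sqrt{u_a}\Big\}.
\end{gather*}
Up to a factor independent of $R$, the volume $|W(R)|$ is comparable to
$\sigma_0(K_\alpha(R))$.

{\bf 1.} Let $\xi\in W(R)$ and $R\ge1$. By (\ref{shell}), the vector
$\xi'=\sum_a\nu p_a(y(\xi))a$ lies in $\alpha+CRQ$. We have
$\xi=\lambda\xi'$, where $\lambda\sim1$ and
$|\lambda-1|\lesssim R/\sqrt\nu$. Also $\alpha/\sqrt\nu\in Q$. Thus
$W(R)\subset\alpha+CRQ$, and $|W(R)|\lesssim R^n|Q|$.

{\bf 2.} Let $\xi=\alpha+\sum_as_aa$ with $0<s_a\le\tau(1+\sqrt{u_a})$.
Put $x=y(\xi)$ and $h=1+H_\alpha(x)$. The conditions
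\[
\nu p_a(x'')=u_a\quad(a\in\I),\qquad \nu p_a(x'')\le1\quad(a\in\J)
\]
become linear after taking logarithms. They are solved by $y(\alpha)$,
completed with large coordinates outside $T$. By
(\ref{shell})--(\ref{pinned}), $x$ violates each linear condition by
$O(h)$.

Hoffman's theorem \cite{Hof} states that the distance from a point to a
nonempty polyhedron $\{Mx\le b\}$ is at most a constant, depending only on
$M$, times the largest violation. So some solution $x''$ lies within
$O(h)$ of $x$. Since $P(x'')\le1+q/\nu$, the point $x'=x''+(q/\nu)\one$ is
in $D$. Lemma \ref{IJ} gives $H_\alpha(x'')=0$, so $H_\alpha(x')\le C$.
Moreover,
\[
(1+\sqrt{u_a})\,|a\cdot(x'-x)|\lesssim h,\qquad a\in A,
\]
where we use (\ref{pinned}) for $a\in\I$. As $x$ minimizes $\xi\cdot x$ on
$D$,
\[
0\le\xi\cdot(x'-x)\le C-h+C\tau h.
\]
For a small constant $\tau$, all these $\xi$ therefore lie in $W(C)$.
Hence $|W(C)|\gtrsim|Q|$.

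The two steps give
$\sigma_0(K_\alpha(R))\lesssim R^n\sigma_0(K_\alpha(C))
\lesssim R^n\int e^{-H_\alpha}d\sigma$. Finally,
$\int e^{-H_\alpha/R}d\sigma\le\sum_{j\ge1}e^{1-j}\sigma_0(K_\alpha(jR))$,
which proves (\ref{growth}) with $d=n$. \qed

Lemmas \ref{negative}--\ref{levi} reduce Theorems One and Two to Theorem
Three.

\section{A fundamental lemma on monomials}

The sets $K_\gamma(R)$ can be arbitrarily long, and they need not shrink
geometrically as $|\gamma|$ grows. The following statement replaces such
shrinking.

\head{Lemma One}{\it There is $c_0>0$ with the following property. Let
$\alpha,\gamma$ be lattice points such that
\begin{equation}\label{gap}
|\gamma|\ge2^L|\alpha|,\qquad 1\le R\le c_0L,\qquad
K_\alpha(R)\cap K_\gamma(R)\ne\emptyset.
\end{equation}
Then, for every lattice point $\beta\in U_\alpha(1/8)$, the oscillation of
$\beta\cdot x$ on $K_\gamma(R)$ is at most $2^{-L/4}$.}

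\medskip
\pf Take $\nu,u_a,\I,\J$ associated with $\beta$. Fix $x$ in the
intersection, so that $H_\beta(x)\le3R$ by Lemma \ref{slow}. Let
$x'\in K_\gamma(R)$ be arbitrary, and put
\[
v_a=\nu p_a(x),\qquad v_a'=\nu p_a(x'),\qquad \mu=\sqrt{R2^{-L}}.
\]
Applying (\ref{shell}) to $\gamma$, at both $x$ and $x'$, gives
\begin{equation}\label{fine}
\big|\sqrt{v_a}-\sqrt{v_a'}\big|\lesssim\mu,\qquad
\Big|\sum_{a\in A}(v_a-v_a')\Big|\lesssim\mu^2.
\end{equation}
Applying (\ref{shell})--(\ref{pinned}) to $\beta$ at $x$ gives
\begin{equation}\label{coarse}
v_a\ge e^{-CR}u_a,\quad |v_a-u_a|\lesssim R\sqrt{u_a}\quad(a\in\I),
\qquad v_a\lesssim R\quad(a\in\J).
\end{equation}
Since $L\ge R/c_0$, the quantity $e^{CR}\mu$ is as small as we wish when
$c_0$ is small.

For $a\in\I$, let $s_a=a\cdot(x'-x)$, so that $v'_a=v_ae^{-s_a}$. From
(\ref{fine})--(\ref{coarse}),
\[
|s_a|\lesssim\frac{\mu}{\sqrt{v_a}}\le\frac{e^{CR}\mu}{\sqrt{u_a}},
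\qquad v_as_a=v_a-v_a'+O(\mu^2).
\]
By Lemma \ref{IJ}, no index of $\J$ is needed to expand $\beta$. Thus
\begin{align*}
\beta\cdot(x'-x)&=\sum_{a\in\I}\big(v_a+O(R\sqrt{u_a})\big)s_a\\
&=\sum_{a\in\I}(v_a-v_a')+O(Re^{CR}\mu)
=-\sum_{a\in\J}(v_a-v_a')+O(Re^{CR}\mu).
\end{align*}
Each term of the last sum is $O(\mu\sqrt R)$. Altogether
$|\beta\cdot(x'-x)|\le e^{CR}2^{-L/2}$ with a larger $C$. This is at most
$\frac122^{-L/4}$ for small $c_0$. \qed

We also take $c_0$ so small that (\ref{gap}) implies $2R\,2^{-L/4}\le1$.

\section{Point-wise estimates on partial projections}

From now on we assume (\ref{growth}). Let $\Theta_\alpha(R)$ be the image
of $RE_\alpha$ in $\mathbb T^n=\R^n/2\pi\Z^n$. For a lattice point
$\alpha$, define
\begin{gather*}
Z_\alpha=\int e^{-H_\alpha}d\sigma_0,\qquad m_\alpha=|\Theta_\alpha(1)|,\\
B(\alpha,\theta,R)=\big(K_\alpha(R)\cap\partial D\big)\times
\big(\theta+\Theta_\alpha(R)\big).
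\end{gather*}
We call the sets $B(\alpha,\theta,R)$ {\it balls}.

Since $RE_\alpha$ is covered by $O(R^n)$ translates of $E_\alpha$, we have
$|\Theta_\alpha(R)|\lesssim R^nm_\alpha$ for $R\ge1$. By (\ref{growth}),
\[
\sigma_0(K_\alpha(R))\lesssim R^dZ_\alpha,\qquad
Z_\alpha\le\sigma_0(K_\alpha(R))+Ce^{-R/2}Z_\alpha.
\]
Hence there is a constant $R_0\ge2q+1$ such that
\begin{equation}\label{volume}
\tfrac12Z_\alpha m_\alpha\le\sigma\big(B(\alpha,\theta,R)\big)
\le CR^{d+n}Z_\alpha m_\alpha,\qquad R\ge R_0.
\end{equation}
Sums over $R$ will run through $R_0,2R_0,4R_0,\ldots$, and $\chi$ denotes
an indicator function.

\begin{lemma}\label{poisson}
If $\psi$ is a normalized bump function at $\alpha$, then for every $N$
\[
\Big|\sum_{\beta\in\Z^T}\psi(\beta)e^{\ii\beta\cdot\theta}\Big|
\le\frac{C_N}{m_\alpha}\sum_RR^{-N}\chi_{\Theta_\alpha(R)}(\theta).
\]
\end{lemma}

\pf Only the coordinates in $T$ matter. The unit ball of
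$\|\cdot\|_\alpha$ is the polar of $E_\alpha'$, so its volume is
comparable to $1/|E'_\alpha|$. By integration by parts,
$\int\psi(\beta)e^{\ii\beta\cdot t}d\beta$ is $O(1/|E'_\alpha|)$
everywhere, and is at most $C_NR^{-N}/|E'_\alpha|$ in modulus for
$t\notin RE'_\alpha$.

Suppose that $\theta$ has $M$ lifts in $RE'_\alpha$. Then every point of
$\theta+\Theta_\alpha(1)$ has at least $M$ lifts in $(R+1)E'_\alpha$. So
$Mm_\alpha\lesssim R^n|E'_\alpha|$. Poisson summation completes the proof.
\qed

\begin{cor}\label{engulf}
There is a constant $R_1\ge1$ such that, under (\ref{gap}), $H_\alpha$
oscillates by at most $1$ on $K_\gamma(R)$, and
$\Theta_\gamma(2R)\subset\Theta_\alpha(R_1)$.
\end{cor}

\pf The first statement follows from Lemma One with $\beta=\alpha$. Let
$F(\theta)=\sum_\beta\psi_\alpha(\beta)e^{\ii\beta\cdot\theta}$. Then
$\|F\|_1\ge\psi_\alpha(\alpha)=1$. By Lemma \ref{poisson}, the integral of
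$|F|$ outside $\Theta_\alpha(C)$ is at most $1/2$ for a large $C$. Hence
$F(0)=\max|F|\gtrsim1/m_\alpha$.

For $\theta\in2RE_\gamma$, Lemma One gives $|\beta\cdot\theta|\le1$ in
every term of $F$. So $|F(\theta)|\ge F(0)/2\gtrsim1/m_\alpha$. Outside
$\Theta_\alpha(R_1)$, however, $|F|\le C/(R_1m_\alpha)$. Choose $R_1$
large. \qed

Let $\varphi$ be smooth and even, with $\varphi(s)=1$ for $|s|\le1$ and
$\varphi(s)=0$ for $|s|\ge2$. Put
$\phi_k(s)=\varphi(2^{-k}s)-\varphi(2^{1-k}s)$ for $k\ge0$. The partial
projection $\Sz_k$ is the operator with kernel
\[
S_k(z,w)=\sum_{\alpha\in\HH_k}S_{k\alpha}(z,w),\qquad
S_{k\alpha}(z,w)=\sum_\beta\phi_k(|\beta|)\,\delta_\alpha(\beta)\,
\frac{z^\beta\overline{w^\beta}}{\|z^\beta\|_2^2}.
\]
Thus $\Sz f$ is the mean value of $f$ plus $\sum_{k\ge0}\Sz_kf$.

For $z=(x,\theta)$ and $w=(x',\theta')$, let $\chi_{\alpha R}(z,w)$ be $1$
if $x,x'\in K_\alpha(R)$ and $\theta-\theta'\in\Theta_\alpha(R)$, and $0$
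otherwise.

\begin{lemma}\label{kernel}
If $\ve$ is small enough, then for every $N$
\begin{equation}\label{size}
|S_{k\alpha}(z,w)|\le\frac{C_N}{Z_\alpha m_\alpha}
\sum_RR^{-N}\chi_{\alpha R}(z,w).
\end{equation}
Moreover, the absolute values of the terms of $S_{k\alpha}(z,w)$ add up to
$O(1/(Z_\alpha m_\alpha))$.
\end{lemma}

\pf For $\beta=\alpha+v$ with $v\in\R^T$, we have
$z^\beta\overline{w^\beta}/\|z^\beta\|_2^2
=e^{\ii\beta\cdot(\theta-\theta')}\Lambda(v)$, where
\[
\Lambda(v)=\frac{\exp\big\{-\frac12\big(H_\alpha(x)+H_\alpha(x')
+v\cdot(x+x'-2y)\big)\big\}}
{\int\exp\{-H_\alpha(s)-v\cdot(s-y)\}\,d\sigma_0(s)}.
\]
Let $v$ be complex, with real and imaginary parts of norm at most $4\ve$.
By (\ref{linear}),
$|e^{-v\cdot(s-y)}-1|\le C\ve e^{H_\alpha(s)/2}$ with an absolute
constant. By (\ref{growth}), the denominator is $Z_\alpha(1+O(\ve))$.

Fix $\ve$ so that its modulus is at least $Z_\alpha/2$. Then $\Lambda$ is
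holomorphic in this region, and
\[
|\Lambda(v)|\lesssim Z_\alpha^{-1}e^{-(H_\alpha(x)+H_\alpha(x'))/4}.
\]
By Cauchy's estimates, its derivatives along unit vectors obey the same
bound for real $\|v\|_\alpha\le2\ve$. The derivatives of $\phi_k(|\beta|)$
along unit vectors are bounded, by the second inequality in
(\ref{linear}). So the coefficient of
$e^{\ii\beta\cdot(\theta-\theta')}$ in $S_{k\alpha}$ is a normalized bump
function times $Z_\alpha^{-1}e^{-(H_\alpha(x)+H_\alpha(x'))/4}$. Lemma
\ref{poisson} gives (\ref{size}).

At $\theta=0$, the same lemma shows that $U_\alpha(1/2)$ contains
$O(1/m_\alpha)$ lattice points. This gives the last statement. \qed

Define the maximal operators
\[
\M_Rf(x,\theta)=\sup_{\alpha\in\HH:\ x\in K_\alpha(R)}\
\frac1{\sigma(B(\alpha,\theta,R))}\int_{B(\alpha,\theta,R)}|f|\,d\sigma.
\]
Combining (\ref{size}), (\ref{volume}) and Lemma \ref{overlap}, we obtain
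\begin{equation}\label{dom}
|\Sz_kf|\le C_N\sum_RR^{-N}\M_Rf
\end{equation}
for every $N$. The same three facts give, for $R\ge R_0$,
\begin{equation}\label{tail}
\int|S_k(z,w)|\,d\sigma(z)\le C,\qquad
\sum_{\alpha\in\HH_k}\int_{\chi_{\alpha R}(z,w)=0}|S_{k\alpha}(z,w)|\,d\sigma(z)
\le CR^{-2}.
\end{equation}

Let $w=(x',\theta')$ and $j\ge0$. By Lemmas \ref{floor} and \ref{slow},
there is $\gamma\in\HH$ with $|\gamma|\sim2^j$ and
$H_\gamma(x')\le2q+1\le R_0$. Fix one, and set
\[
B_j(w)=B(\gamma,\theta',R_0),\qquad B_j^*(w)=B(\gamma,\theta',R_0+R_1).
\]

\begin{lemma}
For $j,k\ge0$ and $\widetilde w\in B_j(w)$,
\begin{align}
\int_{X\setminus B_j^*(w)}|S_k(z,w)|\,d\sigma(z)&\le C(1+k-j)^{-2},
\qquad k\ge j,\label{high}\\
\int_X|S_k(z,w)-S_k(z,\widetilde w)|\,d\sigma(z)&\le C(1+j-k)^{-2},
\qquad k\le j.\label{low}
\end{align}
\end{lemma}

\pf Let $L=|k-j|-C$, with $C$ chosen so that $|\gamma|$ and $|\alpha|$
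differ by a factor at least $2^L$ for $\alpha\in\HH_k$. Put $R=c_0L$. By
the first estimate in (\ref{tail}), we may assume $R\ge R_0$.

{\bf 1.} Suppose $k\ge j$. If $\chi_{\alpha R}(z,w)=1$, then
$x'\in K_\alpha(R)\cap K_\gamma(R)$. Corollary \ref{engulf}, with $\alpha$
and $\gamma$ interchanged, shows that $z\in B_j^*(w)$. So (\ref{high})
follows from (\ref{tail}).

{\bf 2.} Suppose $k\le j$. Let $G_\alpha$ be the set of $z$ with
$\chi_{\alpha R}(z,w)=1$ or $\chi_{\alpha R}(z,\widetilde w)=1$. By
(\ref{tail}), the integrals of
$|S_{k\alpha}(z,w)-S_{k\alpha}(z,\widetilde w)|$ off $G_\alpha$ add up to
$O(R^{-2})$.

At most $CR^q$ of the sets $G_\alpha$ are nonempty. For each of these,
(\ref{gap}) holds. By Lemma One,
$\widetilde w^\beta/w^\beta=1+O(2^{-L/4})$ in every term of $S_{k\alpha}$.
The last statement of Lemma \ref{kernel} then gives
\[
|S_{k\alpha}(z,w)-S_{k\alpha}(z,\widetilde w)|
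\lesssim\frac{2^{-L/4}}{Z_\alpha m_\alpha}.
\]
By (\ref{volume}), the integrals over the sets $G_\alpha$ add up to
$O(R^{q+d+n}2^{-L/4})$. \qed

\section{Conclusion on the $\LL^p$ and weak type estimates}

We prove Theorem Three, assuming the next lemma.

\begin{lemma}\label{maximal}
For $R\ge R_0$ and $\lambda>0$,
\[
\sigma\{\M_Rf>\lambda\}\le CR^{q+d+n+1}\,\|f\|_1/\lambda.
\]
\end{lemma}

\head{The $\LL^p$-estimate}Each $\M_R$ is a contraction on $\LL^\infty$.
By Lemma \ref{maximal} and interpolation, the right side of (\ref{dom}) is
bounded on $\LL^p$, $1<p<\infty$, when $N$ is large. Therefore the map
$(f_k)\mapsto(\Sz_kf_k)$ is bounded on $\LL^p(\ell^\infty)$ and on
$\LL^p(\ell^p)$. For $1<p\le2$, interpolation as in \cite{NSW} gives
boundedness on $\LL^p(\ell^2)$.

Let $\Delta_k$ be the Fourier multiplier $\phi_k$ along the circles
$t\mapsto e^{\ii t}z$, and put
$\widetilde\Delta_k=\sum_{|l-k|\le1}\Delta_l$. Then
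$\Delta_k\Sz=\Sz_k=\Sz_k\widetilde\Delta_k$. The classical
Littlewood--Paley inequalities on each circle give
\[
\Big\|\sum_k\Sz_kf\Big\|_p
\lesssim\Big\|\Big(\sum_k|\Sz_k\widetilde\Delta_kf|^2\Big)^{1/2}\Big\|_p
\lesssim\Big\|\Big(\sum_k|\widetilde\Delta_kf|^2\Big)^{1/2}\Big\|_p
\lesssim\|f\|_p.
\]
The range $p>2$ follows by duality.

\head{The weak type estimate}Write $\Sz^j=\sum_{k=0}^j\Sz_k$, with
$\Sz^{-1}=0$ and $B_{-1}(w)=X$. Up to the mean value of $g$, the function
$\Sz^jg$ is a smooth Fourier mean of $\Sz g$ along the circles above. The
Hardy--Littlewood theorem on the circle gives
\begin{equation}\label{trunc}
\big\|\sup_j|\Sz^jg|\big\|_2\lesssim\|g\|_2.
\end{equation}

Fix $\ell\ge0$ and $\lambda>0$. Let $\mu=\sum_i\mu_i$ be a finite sum,
where $\mu_i$ is a point mass of size $b_i>0$ at
$w_i\in\partial D\times\mathbb T^n$. Put $b=\sum_ib_i$. We claim that
\begin{equation}\label{masses}
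\sigma\{|\Sz^\ell\mu|>3\lambda\}\le Cb/\lambda,
\end{equation}
uniformly in $\ell$. We may assume $b/\lambda\le\sigma(X)$.

Choose disjoint sets $F_1,F_2,\ldots$ inductively. Let $j_i$ be the
largest $j\in\{-1,\ldots,\ell\}$ with
\[
\sigma\Big(B_j(w_i)\setminus\bigcup_{h<i}F_h\Big)\ge b_i/\lambda.
\]
The value $j=-1$ always qualifies. As $\sigma$ has no atoms, the set
displayed for $j=j_i$ has a subset $F_i$ of measure $b_i/\lambda$. Let
\[
G=\bigcup_{j_i<\ell}B_{j_i+1}(w_i),\qquad
G^*=\bigcup_{j_i<\ell}B^*_{j_i+1}(w_i).
\]
By maximality of $j_i$, the part of $B_{j_i+1}(w_i)$ outside
$\bigcup_hF_h$ has measure less than $b_i/\lambda$. So
$\sigma(G)\le2b/\lambda$. By (\ref{volume}),
$\M_{2R_0+R_1}\chi_G\ge c$ on $G^*$. Lemma \ref{maximal} then gives
$\sigma(G^*)\lesssim b/\lambda$.

Now split
\[
\Sz^\ell\mu=\sum_i(\Sz^\ell-\Sz^{j_i})\mu_i
+\sum_i\Sz^{j_i}(\mu_i-\lambda\chi_{F_i})
+\lambda\sum_i\Sz^{j_i}\chi_{F_i}.
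\]
By (\ref{high}), the first sum has norm $O(b)$ in $\LL^1(X\setminus G^*)$.
By (\ref{low}), the second has norm $O(b)$ in $\LL^1(X)$, because
$F_i\subset B_{j_i}(w_i)$ and $\lambda\sigma(F_i)=b_i$. For the third,
self-adjointness and (\ref{trunc}) give
\[
\Big|\Big\langle\sum_i\Sz^{j_i}\chi_{F_i},g\Big\rangle\Big|
\le\int_{\bigcup F_i}\sup_j|\Sz^jg|\,d\sigma
\lesssim(b/\lambda)^{1/2}\|g\|_2.
\]
Three applications of Chebyshev's inequality prove (\ref{masses}).

The kernel of $\Sz^\ell$ is a polynomial. So, for $f\ge0$, the function
$\Sz^\ell f$ is a uniform limit of functions $\Sz^\ell\mu$ with
$b=\|f\|_1$. Thus the operators $\Sz^\ell$ are uniformly of weak type
$(1,1)$. For $f\in\LL^2$, let $\ell\to\infty$ and add the mean value of
$f$. This gives the first estimate in (\ref{result}), and $\Sz$ extends to
$\LL^1$ by density. \qed

\section{Proof of the maximal inequality}

It remains to prove Lemma \ref{maximal}. Call
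$\lfloor\log_2|\alpha|\rfloor$ the {\it level} of $\alpha\in\HH$, and put
$L=\lceil R/c_0\rceil$.

By Lemma \ref{overlap}, each level can be colored with $CR^q$ colors so
that distinct indices of the same level and color have disjoint sets
$K_\alpha(R)$. Group the indices by their color and by their level modulo
$L+1$. This produces $O(R^{q+1})$ classes. If $\alpha,\gamma$ belong to
one class, $|\alpha|\le|\gamma|$, and $K_\alpha(R)$ meets $K_\gamma(R)$,
then
\begin{equation}\label{alt}
\gamma=\alpha\qquad\text{or}\qquad|\gamma|\ge2^L|\alpha|.
\end{equation}

The set $\{\M_Rf>\lambda\}$ is covered by the balls $B(\alpha,\theta,R)$
on which the average of $|f|$ exceeds $\lambda$. Consider those belonging
to one class. Go through the levels in increasing order. At each level,
select a maximal family of these balls that are disjoint from each other
and from all balls selected earlier. This family is finite by
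(\ref{volume}).

Every ball $B(\gamma,\theta',R)$ under consideration meets a selected ball
$B(\alpha,\theta,R)$ of no higher level, so (\ref{alt}) applies. In the
first case it lies in $B(\alpha,\theta,3R)$. In the second case
(\ref{gap}) holds, and Corollary \ref{engulf} places it in
$B(\alpha,\theta,R+R_1)$. By (\ref{volume}) and disjointness,
\[
\sum_{\rm selected}\sigma\big(B(\alpha,\theta,3R+R_1)\big)
\lesssim R^{d+n}\sum_{\rm selected}\sigma\big(B(\alpha,\theta,R)\big)
\le R^{d+n}\|f\|_1/\lambda.
\]
Summing over the classes proves the lemma. \qed

\end{document}
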